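\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title[Amalgamated subgroups]{Generation of finite groups from amalgamated subgroups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

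\begin{document}

\begin{abstract}
Let $A$ and $B$ be finite groups with a common subgroup $C$. A completion of
this amalgam is a finite group generated by copies of $A$ and $B$ that meet in
$C$. We prove that, for each fixed $d\geq2$, no algorithm decides whether every
completion is $d$-generated, even when $d+1$ generators are known to suffice.
In particular, the rank of the profinite completion of a virtually free group
is not computable. The range $d\geq2$ is optimal. The proof encodes a counter
machine in first cohomology in characteristic $7$. A centralizer estimate for
wreath products, combined with the crown formula, shows that no other chief
factor affects the answer.
\end{abstract}

\maketitle

\section{Introduction}

Let $d(X)$ be the smallest number of elements that generate a group $X$.
Several theorems bound $d(G)$, for finite $G$, in terms of subgroups. If every
Sylow subgroup is $d$-generated, then $d(G)\leq d+1$ \cite{Gur,Luc89}.
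Sater \cite{Sater} recently reached the same conclusion from any family of
$d$-generated subgroups whose indices have no common divisor, extending a
theorem of Kov\'acs and Sim on soluble groups \cite{KS}.

Behind these results lies a more general problem: given subgroups that generate
a finite group $G$, determine how large $d(G)$ can be. Ribes and Wong \cite{RW}
asked whether two finite groups $A$ and $B$ always generate a finite group
needing $d(A)+d(B)$ generators, as the Grushko--Neumann theorem suggests.
Kov\'acs and Sim showed that this fails within the class of soluble groups, and
Lucchini showed that it fails in general \cite{Luc01a}. Upper and lower bounds
were then obtained in \cite{Luc01b,AH}. We prove that, once the intersection of
the two subgroups is part of the data, the problem has no algorithmic solution.

An \emph{amalgam} $\cA=(A,B,C)$ consists of finite groups $A$ and $B$ with a
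common subgroup $C$. A \emph{completion} of $\cA$ is a finite group generated by
embedded copies of $A$ and $B$, where the embeddings agree on $C$ and the copies
meet exactly in $C$. Let $d(\cA)$ be the largest value of $d(G)$ over all
completions $G$.

\begin{theorem}\label{thm:main}
There is an algorithm which, given an integer $d\geq2$ and a two-counter machine
$\cM$, constructs an amalgam $\cA$ such that
\[
 d(\cA)=
 \begin{cases}
 d+1&\text{if $\cM$ halts},\\
 d&\text{if $\cM$ does not halt}.
 \end{cases}
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $d\geq2$.
\begin{enumerate}
\item It is undecidable whether every completion of a given amalgam is
$d$-generated.
\item It is undecidable whether the profinite completion of a virtually free
group, given by a finite presentation, is topologically $d$-generated.
\item For amalgams with $d(\cA)>d$, the least order of a completion that is not
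$d$-generated is bounded by no computable function of $|A||B|$.
\end{enumerate}
\end{corollary}

The case $d=1$ is decidable: all completions are cyclic exactly when one of $A$
and $B$ is cyclic and the other equals $C$.

The closest earlier result is due to Bridson and Wilton
\cite[Theorem~D and Section~8]{BW}, who proved that profinite rank is not
computable for residually finite hyperbolic groups. They start from the
undecidability of the existence of a nontrivial finite quotient. That question
is trivial for virtually free groups, and our method is different.

Four published inputs enter the proof. Minsky showed that halting is undecidable
for two-counter machines \cite{Minsky}. Dalla Volta and Lucchini described the
finite groups needing more generators than their proper quotients \cite{DVL},
and Detomi and Lucchini bounded the relevant conditional probability \cite{DL}.
As in \cite{Sater}, these two results reduce an upper bound for $d(G)$ to a
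count. The existence of blocks of defect zero \cite{GO} bounds the Sylow
$7$-subgroups of simple groups.

We also borrow two ideas. Errors in the simulation of a machine are damped by
doubling a dimension at each step. This device is due to Mehta, Slofstra and
Zhao \cite{MSZ}, and statements like our Proposition~\ref{prop:machine} underlie
the recent proofs that linear rank inequalities are undecidable
\cite{Bag1,Bag2}. We include a proof of that proposition but claim no novelty
for it. The encoding of a finitely presented algebra by triangular matrices with
some entries made invertible follows Neeman, Ranicki and Schofield \cite{NRS}.

Two ingredients are new. The first is an amalgam whose cocycles measure how
nearly a tuple of matrices solves a system of equations. The second is a bound
on the number of homomorphisms from this amalgam to an arbitrary finite group,
strong enough to reach $d=2$.

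\section{Preliminaries}

Throughout, $F=\mathbb F_7$. Modules are finite left modules, and
$g^x=x^{-1}gx$.

\subsection{Completions and cocycles}

For a finitely generated group $\Gamma$, let $\hat d(\Gamma)$ be the largest
value of $d(G)$ over the finite quotients $G$ of $\Gamma$. It equals the least
number of topological generators of the profinite completion of $\Gamma$.

\begin{lemma}[Completions]\label{lem:completions}
If $\cA=(A,B,C)$, then $d(\cA)=\hat d(A*_CB)$.
\end{lemma}

\begin{proof}
Every completion is a quotient of $A*_CB$. This group is virtually free
\cite[II.2.6]{Serre}, and hence residually finite. So each of its finite
quotients is an image of a finite quotient into which the set $A\cup B$ injects.
The latter quotient is a completion.
\end{proof}

Let $M$ be an $\mathbb F_\ell\Gamma$-module. We write $Z^1(\Gamma,M)$ for the
space of maps $c:\Gamma\to M$ with $c(gh)=c(g)+gc(h)$, and extend each such map
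linearly to $\mathbb F_\ell\Gamma$. If $a,b\in\mathbb F_\ell\Gamma$ and $b$ lies
in the augmentation ideal, then
\begin{equation}\label{eq:cocycle}
 c(ab)=a\,c(b),\qquad
 c(gbg^{-1})=g\,c(b)\quad\text{whenever $g\in\Gamma$ and $c(g)=0$.}
\end{equation}

\begin{lemma}[Lower bound]\label{lem:lower}
We have $\dim Z^1(\Gamma,M)\leq\hat d(\Gamma)\dim M$.
\end{lemma}

\begin{proof}
Each cocycle defines a homomorphism $\Gamma\to M\rtimes\GL(M)$. These finitely
many homomorphisms factor through one finite quotient $G$, and each is
determined by its values on $d(G)$ elements.
\end{proof}

If $N\unlhd L$ and $\bar f:\Gamma\to L/N$ is a homomorphism, a \emph{lift} of
$\bar f$ is a homomorphism $\Gamma\to L$ inducing $\bar f$. Cocycles are the
special case $N=M$ and $L=M\rtimes G$, where $G$ is the image of $\Gamma$ in
$\GL(M)$.

\subsection{Critical crowns}

Let $L$ be a finite group with a unique minimal normal subgroup $N$. Let $L_s$
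be the group of $s$-tuples in $L^s$ whose entries are congruent modulo $N$, and
let $\Aut_N(L)$ be the group of automorphisms of $L$ that act trivially on
$L/N$. For $m\geq d(L)$, let $P_{L,N}(m)$ be the probability that $m$ random
elements generate $L$, given that they generate $L$ modulo $N$.

\begin{proposition}[Dalla Volta--Lucchini]\label{prop:crown}
Let $m\geq2$, and let $G$ be a finite group with no abelian minimal normal
subgroup. Suppose that $d(G)>m$ and that all proper quotients of $G$ are
$m$-generated. Then $G\cong L_s$, with $L$ as above, $N$ nonabelian,
$d(L)\leq m$, and
\[
 s=1+\frac{P_{L,N}(m)|N|^m}{|\Aut_N(L)|}.
\]
\end{proposition}

See \cite[Theorems~1.4 and 2.7]{DVL}. The inequality $d(L)\leq m$ follows from
$d(L)=\max\{2,d(L/N)\}$, proved in \cite{LM}.

\begin{proposition}[Detomi--Lucchini]\label{prop:half}
If $N$ is nonabelian and $m\geq d(L)$, then $P_{L,N}(m)\geq1/2$.
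\end{proposition}

This is proved in \cite{DL}.

\begin{proposition}[Defect zero]\label{prop:sylow}
If $N$ is a direct product of nonabelian finite simple groups, then
$|N|_7\leq|N|^{1/2}$.
\end{proposition}

Indeed, by \cite[Corollary~2]{GO}, every nonabelian finite simple group $S$ has
an irreducible character whose degree is divisible by $|S|_7$. The square of
that degree is less than $|S|$.

\begin{lemma}[Upper bound]\label{lem:upper}
Let $\Gamma$ be finitely generated and $m\geq2$. Suppose that:
\begin{enumerate}
\item $\dim Z^1(\Gamma,M)\leq m\dim M$ for every prime $\ell$ and every
$\mathbb F_\ell\Gamma$-module $M$;
\item whenever $N$ is a nonabelian minimal normal subgroup of a finite group
$L$, each homomorphism $\Gamma\to L/N$ has at most $|N|^m/2$ lifts.
\end{enumerate}
Then $\hat d(\Gamma)\leq m$.
\end{lemma}

\begin{proof}
Suppose not, and let $G$ be a finite quotient of least order with $d(G)>m$.

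Assume that $G$ has an abelian minimal normal subgroup $N$. Choose
$g_1,\dots,g_m$ generating $G$ modulo $N$. For each $(n_i)\in N^m$, the subgroup
$\gen{n_1g_1,\dots,n_mg_m}$ is a proper supplement to $N$, hence a complement.
Different tuples give different complements, so $|Z^1(G/N,N)|\geq|N|^m$. Writing
$G$ as a semidirect product, projection to $N$ is a further cocycle, not
inflated from $G/N$. This contradicts (1).

So Proposition~\ref{prop:crown} applies and $G\cong L_s$. The $s$ coordinate
projections $L_s\to L$ are surjective, have distinct kernels, and agree modulo
$N$. Composing them with the elements of $\Aut_N(L)$ gives $s|\Aut_N(L)|$
distinct lifts of one homomorphism $\Gamma\to L/N$. By
Propositions~\ref{prop:crown} and~\ref{prop:half}, this number exceeds
$|N|^m/2$, contrary to (2).
\end{proof}

\subsection{Counter machines}

A \emph{two-counter machine} has finitely many states, including an initial
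state $q_0$ and a halting state. Its two counters hold nonnegative integers and
start at zero. The \emph{signature} of the counters is $(s_1,s_2)$, where
$s_i=0$ if counter $i$ is zero and $s_i=1$ otherwise. For each nonhalting state
and each signature, the program gives the next state and one operation: do
nothing, add $1$ to a counter, or subtract $1$ from a nonzero counter. It is
undecidable whether such a machine halts \cite[Chapter~14]{Minsky}.

Fix a machine $\cM$. All constants implied by $O(\cdot)$ below depend only on
$\cM$ and can be computed from it.

Let $\Sigma$ be a finite set of polynomials over $F$ in noncommuting letters
$x_0,\dots,x_r$. The \emph{defect} of a tuple $X=(X_0,\dots,X_r)$ of
endomorphisms of a finite $F$-space $E$ is $\sum_{f\in\Sigma}\rank f(X)$. A
tuple of defect zero is a \emph{solution}.

\begin{proposition}[Damped simulation]\label{prop:machine}
From $\cM$ one can compute a finite set $\Sigma$ of polynomials of degree at
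most $2$ with the following properties.
\begin{enumerate}
\item There is a solution on a nonzero space.
\item If $\cM$ halts, there is a solution with $\ker X_0\neq0$.
\item If $\cM$ does not halt, every tuple of defect $\eta$ has
$\dim\ker X_0=O(\eta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may ignore the restriction on degrees. Indeed, a subword $xy$ can be replaced
by a new letter $z$ at the cost of adding the polynomial $z-xy$. Old solutions
extend to new ones, and a new tuple of defect $\eta$ restricts to an old tuple
of defect $O(\eta)$.

Take the letters $x_0$; $g_q$ for each state $q$; $u_i,w_i,\pi_i$ for $i=1,2$;
and $a_e,b_e$ for $e=0,1$. Put into $\Sigma$ the polynomials expressing the
following identities:
\begin{itemize}
\item $\pi_iu_i=0$;
\item $u_i$ and $w_i$ commute with $w_j$ and $\pi_j$ for $j\neq i$;
\item $a_e$ commutes with $w_i$ and $\pi_i$.
\end{itemize}
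We also impose \emph{rules} $\alpha_1,\dots,\alpha_j\Rightarrow\beta$. Such a
rule stands for the polynomial $\beta-\sum\lambda_i\alpha_i$, where the
$\lambda_i$ are new letters. Given values of the other letters, the $\lambda_i$
can be chosen to make this polynomial vanish exactly when $\beta$ kills the
common kernel of the $\alpha_i$. The initial rules are
\[
 x_0\Rightarrow g_{q_0},\qquad x_0\Rightarrow w_1,\qquad x_0\Rightarrow w_2.
\]
Now take a nonhalting state $q$ and a signature $(s_1,s_2)$, with next state
$q'$. Put $\gamma_i=w_i$ if $s_i=0$ and $\gamma_i=\pi_i$ if $s_i=1$. Let
$(D,D')$ be $(1,1)$, $(u_i,w_i)$ or $(w_i,u_i)$, according as the operation does
nothing, increases counter $i$, or decreases it. Impose
$g_q,\gamma_1,\gamma_2\Rightarrow\beta$ for each $\beta$ in the list
\begin{equation}\label{eq:rules}
 g_{q'}a_eD,\qquad b_ea_eD-D,\qquad b_{1-e}a_eD,\qquad D'D-1
 \qquad(e=0,1).
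\end{equation}

For (1), take $E=F$, let $x_0$ and all $g_q$ act as $1$, and let
$u_i,w_i,\pi_i,a_e,b_e$ act as $0$. The identities hold and the rules are
vacuous.

Let $q(t)$ and $m(t)=(m_1(t),m_2(t))$ be the state and the counter values at
time $t$. For (2), suppose that $\cM$ halts at time $t_0$. Let $E$ have as basis
the pairs $(\omega,\mu)$, where $\omega$ is a binary word of length at most
$t_0$ and $\mu\in\{0,\dots,t_0\}^2$. Let $u_i$ and $w_i$ raise and lower $\mu_i$
by $1$, let $a_e$ append $e$ to $\omega$, and let $b_e$ delete a final letter
$e$. Each gives $0$ when its operation is impossible. Let $\pi_i$ be the
coordinate projection onto the vectors with $\mu_i=0$. The identities hold.

Call $(\omega,\mu)$ \emph{active at time $t$} if $\omega$ has length $t$ and
$\mu=m(t)$. Let $g_q$ be the coordinate projection whose kernel is spanned by
the vectors active at times $t$ with $q(t)=q$. Let $x_0$ be the coordinate
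projection whose kernel is spanned by the vector active at time $0$. The common
kernel of $g_q,\gamma_1,\gamma_2$ is spanned by the vectors active at those
times when $\cM$ has the given state and signature. Such a time $t$ is less than
$t_0$, and $a_eD$ takes vectors active at time $t$ to vectors active at time
$t+1$. All the rules follow.

For (3), take a tuple of defect $\eta$ on $E$. Let $K_t$ consist of the vectors
$v$ such that $g_{q(t)}v=0$ and, for $i=1,2$,
\begin{equation}\label{eq:counter}
 \pi_iw_i^jv=0\quad(0\leq j<m_i(t)),\qquad w_i^{m_i(t)+1}v=0.
\end{equation}
For $f\in\Sigma$ and any endomorphism $Y$, the equation $f(X)Yv=0$ holds on a
subspace of codimension at most $\eta$. A calculation with a vector $v$ that
uses $j$ such equations is therefore valid on a subspace of codimension at most
$j\eta$. In particular, the initial rules give
$\dim\ker X_0\leq\dim K_0+3\eta$.

Let $v\in K_t$, and calculate in this way. By \eqref{eq:counter}, $v$ is killed
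by the $\gamma_i$ belonging to the signature at time $t$. Hence it is killed by
the polynomials \eqref{eq:rules}. We claim that $Dv$ satisfies
\eqref{eq:counter} for time $t+1$. For an unchanged counter, this follows from
the commutation identities. For a decreased counter, it is immediate. For an
increased counter, it follows from $\pi_iu_iv=0$ and $w_iu_iv=v$. Commuting
$a_e$ past the words in \eqref{eq:counter}, we obtain $a_eDv\in K_{t+1}$.

Since $m_i(t)\leq t$, this calculation uses $O((t+1)^2)$ equations. It is valid
on a subspace $K_t'$ of codimension $O((t+1)^2\eta)$ in $K_t$. The map
\[
 K_t'\oplus K_t'\to K_{t+1},\qquad (v_0,v_1)\mapsto a_0Dv_0+a_1Dv_1
\]
is injective, because applying $D'b_e$ recovers $v_e$. Thus
\[
 \dim K_t\leq\tfrac12\dim K_{t+1}+O((t+1)^2\eta).
\]
As $\cM$ never halts, this holds for every $t$. The dimensions are bounded by
$\dim E$, and $\sum_t(t+1)^22^{-t}$ converges. Hence $\dim K_0=O(\eta)$.
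\end{proof}

\section{Modules as approximate solutions}

Let $\Sigma$ be given by Proposition~\ref{prop:machine}. Let $V$ be the space of
polynomials of degree at most $1$ in $x_0,\dots,x_r$. Let $W$ be the space of
polynomials of degree at most $2$, taken modulo the linear span of $\Sigma$.
Multiplication gives a bilinear map $V\times V\to W$, so the arrays
\[
 \begin{pmatrix}t_1&v&w\\0&t_2&v'\\0&0&t_3\end{pmatrix},
 \qquad t_i\in F,\quad t_1t_2t_3=1,\quad v,v'\in V,\quad w\in W,
\]
form a finite group $A_0$ under matrix multiplication. By
Proposition~\ref{prop:machine}(1), the constant $1$ is nonzero in $W$. The
arrays with constant entries therefore form a copy of the upper triangular
subgroup $C$ of $B_0=\SL_3(7)$. Put
\[
 \Lambda=A_0*_CB_0.
\]

Let $T\leq C$ be the diagonal subgroup, and let $\chi_i:T\to F^\times$ be its
coordinate characters. The scalar subgroup $Z\leq T$ has order $3$ and is
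central in $\Lambda$. The \emph{root elements} are the elementary arrays
$e_{12}(v)$, $e_{23}(v)$, $e_{13}(w)$ in $A_0$ and the elementary matrices
$e_{ij}(\lambda)$ in $B_0$. Conjugation by $t\in T$, in the form
$g\mapsto tgt^{-1}$, raises a root element in position $(i,j)$ to the power
$(\chi_i/\chi_j)(t)$.

In the basis $\chi_1,\chi_2$ of the character group $(\mathbb Z/6)^2$ of $T$,
the six roots $\chi_i/\chi_j$ are $\pm(1,-1)$, $\pm(2,1)$ and $\pm(1,2)$. They
are distinct and nontrivial, and the square of a root is neither trivial nor a
root.

\begin{lemma}[Logarithms]\label{lem:log}
Let $g$ be an element of order $7$ in a group containing a finite $7'$-subgroup
$S$. Suppose that $tgt^{-1}=g^{\chi(t)}$ for all $t\in S$, where
$\chi:S\to F^\times$. Then there is a generator $\ell_g$ of the augmentation
ideal of $F\gen g$ such that
\[
 t\ell_gt^{-1}=\chi(t)\ell_g\quad(t\in S),
 \qquad g-1-\ell_g\in\ell_g^2F\gen g.
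\]
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal. The group $S$ acts on the line $I/I^2$ by
$\chi$. By Maschke's theorem, there is an eigenvector $\ell_g\in I$ congruent to
$g-1$ modulo $I^2$. Since $I$ is nilpotent, $\ell_g$ generates $I$.
\end{proof}

Let $M$ be an $F\Lambda$-module. It is the direct sum of its weight spaces for
$T$. Write
\[
 M=M_1\oplus M_2\oplus M_3\oplus M',
\]
where $M_i$ has weight $\chi_i$ and $M'$ is the sum of the other weight spaces.
The monomial matrices in $B_0$ permute the $M_i$ transitively, so these three
spaces have equal dimension. Put
\[
 \delta(M)=\dim M',\qquad
 \kappa(M)=\dim\{m\in M_2:e_{12}(x_0)m=m\}.
\]
Let $\eps_i$ be the projection onto $M_i$. For linear maps $\alpha$ and $\beta$,
write $\alpha\approx\beta$ if $\rank(\alpha-\beta)=O(\delta(M))$. This relation
is preserved by a bounded number of sums and products.

\begin{lemma}[Root elements]\label{lem:root}
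If $g$ is a root element in position $(i,j)$, then $g\approx1+\eps_ig\eps_j$ on
$M$.
\end{lemma}

\begin{proof}
We may assume $g\neq1$. The operator $\ell=\ell_g$ multiplies weights by
$\chi_i/\chi_j$. By the properties of the roots, $\ell$ maps $M_j$ into $M_i$
and the other two spaces $M_a$ into $M'$, while $\ell^2$ maps all three into
$M'$. Hence $\ell(1-\eps_j)$ and $\ell^2$ have rank at most $2\delta(M)$. It
follows that $g-1\approx\ell\approx\eps_i\ell\eps_j$, and then that
$\eps_i\ell\eps_j\approx\eps_i(g-1)\eps_j=\eps_ig\eps_j$.
\end{proof}

\begin{proposition}[Weight inequality]\label{prop:weights}
From $\cM$ one can compute an integer $c_0$ such that, if $\cM$ does not halt,
then $\kappa(M)\leq c_0\,\delta(M)$ for every $F\Lambda$-module $M$.
\end{proposition}

\begin{proof}
For $v\in V$ and $w\in W$, put
\[
 R(v)=\eps_1e_{12}(v)\eps_2,\qquad
 R'(v)=\eps_2e_{23}(v)\eps_3,\qquad
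 R''(w)=\eps_1e_{13}(w)\eps_3.
\]
In $A_0$ we have
\[
 e_{13}(w+w')=e_{13}(w)e_{13}(w'),\qquad
 e_{12}(v)e_{23}(v')=e_{13}(vv')e_{23}(v')e_{12}(v).
\]
Applying Lemma~\ref{lem:root} and comparing the blocks from $M_3$ to $M_1$ gives
\begin{equation}\label{eq:blocks}
 R''(w+w')\approx R''(w)+R''(w'),\qquad R(v)R'(v')\approx R''(vv').
\end{equation}

The matrix $s=e_{12}(1)e_{21}(-1)e_{12}(1)$ is monomial and interchanges $M_1$
and $M_2$. With $S=\eps_2e_{21}(-1)\eps_1$, Lemma~\ref{lem:root} gives
\[
 0=\eps_2s\eps_2\approx\eps_2+SR(1).
\]
So the kernel of $R(1)$ on $M_2$ has dimension $O(\delta(M))$. Since
$\dim M_1=\dim M_2$, there is an isomorphism $J:M_2\to M_1$ with
$J\approx R(1)$. In the same way, there is an isomorphism $J':M_3\to M_2$ with
$J'\approx R'(1)$.

Define $X(v)=J^{-1}R(v)\in\End(M_2)$, so that $X(1)\approx1$. By
\eqref{eq:blocks}, $R(v)R'(1)\approx R''(v)\approx R(1)R'(v)$. Hence
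$R'(v)\approx X(v)J'$, and
\[
 R''(vv')\approx JX(v)X(v')J'.
\]
Put $X_i=X(x_i)$. Each $f\in\Sigma$ is a sum of boundedly many products $vv'$
with $v,v'\in\{1,x_0,\dots,x_r\}$, and this sum is zero in $W$. The first
relation in \eqref{eq:blocks} now gives $f(X_0,\dots,X_r)\approx0$. Thus the
tuple has defect $O(\delta(M))$.

If $m\in M_2$ is fixed by $e_{12}(x_0)$, then $R(x_0)m=\eps_1m=0$. Therefore
$\kappa(M)\leq\dim\ker X_0$, and Proposition~\ref{prop:machine}(3) completes the
proof.
\end{proof}

\section{Centralizers in wreath products}

We now fix $d\geq2$ and define the amalgam. Let $P=(V/Fx_0)\oplus F$, with an
array in $A_0$ acting through its upper left block:
\[
 (\bar u,\lambda)\mapsto(t_1\bar u+\lambda\bar v,\ t_2\lambda).
\]
The vector $y=(0,1)$ generates $P$ as an $A_0$-module, has weight $\chi_2$, and
is fixed by $e_{12}(x_0)$. Put $A=P\rtimes A_0$. This group is generated by $T$,
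$y$ and the root elements of $A_0$. The group $T$ acts by a nontrivial character
on $\gen y$ and on the cyclic group generated by each nontrivial root element.
Hence $A$ is the normal closure of $T$.

Let $n=7^e$ be the least power of $7$ with
\begin{equation}\label{eq:n}
 n\geq c_0,\qquad n\geq20\,(7^4|B_0|+|A|),
\end{equation}
and put $k=(d-1)n$. Let $Q$ be the direct sum of $3k$ copies of the natural
$B_0$-module $F^3$, and put $B=Q\rtimes B_0$. The first basis vectors
$y_1,\dots,y_{3k}$ of these copies have weight $\chi_1$ and generate $Q$ as a
module.

Let $H=\gen h$ be cyclic of order $n$. For a group $X$, write
$\wt X=X^n\rtimes H$ for the regular wreath product. We index the coordinates by
$\mathbb Z/n$ and identify $X$ with coordinate $0$. The amalgam of
Theorem~\ref{thm:main} is
\[
 \cA=(\wt A,\wt B,\wt C),
\]
which is computable from $d$ and $\cM$. Put
\[
 \Gamma=\wt A*_{\wt C}\wt B,\qquad
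 \Delta=\wt A*_{\wt C}\wt B_0,\qquad
 \Gamma_0=\wt A_0*_{\wt C}\wt B_0.
\]
Then $\Gamma_0\leq\Delta\leq\Gamma$. Killing $Q^n$ retracts $\Gamma$ onto
$\Delta$, and killing $P^n$ retracts $\Delta$ onto $\Gamma_0$.

In the rest of this section, $N$ is an arbitrary normal subgroup of a finite
group $L$.

\begin{lemma}[Conjugates]\label{lem:conjugates}
Let $\Theta$ be a group, and consider lifts $f$ of a fixed homomorphism
$\Theta\to L/N$ that have a prescribed restriction to a subgroup $\Theta_1$. Let
$x\in\Theta$ and $\sigma\in\Theta_1$.
\begin{enumerate}
\item If $x$ centralizes $D\leq\Theta_1$, then $f(\sigma^x)$ takes at most
$|C_N(f(D)):C_N(f\gen{D,\sigma})|$ values.
\item Suppose that an element of $\Theta_1$ cyclically permutes subgroups
$D_1,\dots,D_s$ of $\Theta_1$ by conjugation. If $\sigma\in D_1$ and $x$
centralizes $D_2,\dots,D_s$, then $f(\sigma^x)$ takes at most $|N|^{1/s}$
values.
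\end{enumerate}
\end{lemma}

\begin{proof}
Fix one lift $f$. Any other lift $f'$ satisfies $f'(x)=zf(x)$ with
$z\in C_N(f(D))$. Then $f'(\sigma^x)=f(\sigma)^{zf(x)}$ depends only on
$f(\sigma)^z$. This proves (1).

For (2), let $N_i$ be the centralizer in $N$ of $f(D_1),\dots,f(D_i)$, with
$N_0=N$. Let $K_i$ be the centralizer in $N$ of all $f(D_j)$ with $j\neq i$. By
(1), the number of values is at most $|K_1:N_s|$. The cyclic symmetry shows that
the indices $|K_i:N_s|$ are all equal. Moreover $K_i\leq N_{i-1}$ and
$K_i\cap N_i=N_s$. Consequently
\[
 |K_1:N_s|^s\leq\prod_{i=1}^s|N_{i-1}:N_i|\leq|N|.\qedhere
\]
\end{proof}

\begin{lemma}[Lifts on $\Delta$]\label{lem:delta}
A homomorphism $\Delta\to L/N$ has at most $|N|^{3/10}$ lifts $f$ with a
prescribed value $f(h)$.
\end{lemma}

\begin{proof}
Put $h_j=h^{7^j}$ and $N_j=C_N(f(h_j))$. Since
$N_{e-4}\leq\dots\leq N_e=N$, there is a $j$ with $e-4\leq j\leq e-1$ and
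\[
 |N_{j+1}:N_j|\leq|N|^{1/4}.
\]
We choose $j$ using only $f(h)$.

Fix a noncentral element $a\in B_0$. Let $x\in B_0^n$ have entry $a$ at the
indices divisible by $7^{j+1}$ and entry $1$ elsewhere. It commutes with
$h_{j+1}$. Put
\[
 \sigma=h_j^{-1}h_j^x=(x^{-1})^{h_j}x.
\]
By Lemma~\ref{lem:conjugates}(1), there are at most $|N|^{1/4}$ possibilities
for $f(\sigma)$. Fix one.

The element $\sigma$ lies in $B_0^n$, is supported on the indices divisible by
$7^j$, and has entry $a$ at index $0$. Let $D$ be generated by the
$\gen{h_j}$-conjugates of $\sigma$. The $7^j$ conjugates of $D$ under $H$ lie in
$\gen{h,\sigma}$ and are supported on different residue classes modulo $7^j$.
Each $g\in B_0$ centralizes all of them except possibly $D$. By
Lemma~\ref{lem:conjugates}(2), there are at most $|N|^{7^4/n}$ possibilities for
$f(\sigma^g)$. The elements $\sigma^{-1}\sigma^g=[a,g]$ generate the normal
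subgroup $[a,B_0]$, which is $B_0$ because $B_0$ is quasisimple. So there are at
most $|N|^{7^4|B_0|/n}$ possibilities for $f$ on $\wt B_0$. Fix one.

Now $f$ is known on the $n$ coordinate copies of $T$, and $A$ centralizes all of
them except the one at index $0$. The group $A$ is generated by at most $|A|$
elements $t^g$ with $t\in T$ and $g\in A$. Lemma~\ref{lem:conjugates}(2) leaves
at most $|N|^{|A|/n}$ possibilities for $f$ on $A$, and these determine $f$. By
\eqref{eq:n}, the three exponents have sum at most $1/4+1/20=3/10$.
\end{proof}

\begin{proposition}[Lifts on $\Gamma$]\label{prop:lifts}
A homomorphism $\bar f:\Gamma\to L/N$ has at most
\[
 |N|^{13/10}\,(|N|_7)^{d-1}
\]
lifts.
\end{proposition}

\begin{proof}
The subgroup $\Pi=Q^n\rtimes H$ of $\wt B$ is a $7$-group. Let $Y$ be the
preimage of $\bar f(\Pi)$ in $L$. Every lift $f$ maps $\Pi$ into a Sylow
$7$-subgroup $S$ of $Y$. Since $Y=NS$, there are at most $|N|/|N|_7$ such
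subgroups. Given $S$, there are at most $|S\cap N|=|N|_7$ choices for $f(h)$. By
Lemma~\ref{lem:delta}, there are thus at most $|N|^{13/10}$ choices for the pair
consisting of $S$ and $f|_\Delta$. Fix such a pair.

Let $\wt B_0$ act on $L$ by conjugation through $f$. Let $S^*$ be the
intersection of the $\wt B_0$-conjugates of $S$, and put $R=S^*\cap N$. Since
$Q^n$ is normal in $\wt B$, we have $f(Q^n)\leq S^*$. Choose a series
\[
 R=R_0>R_1>\dots>R_l=1
\]
whose factors are chief factors of $S^*\rtimes\wt B_0$. The normal $7$-subgroup
$S^*$ centralizes these factors, and they are $F\wt B_0$-modules.

Let $\psi$ be the character of $T^n$ given by $\chi_1$ on coordinate $0$. It has
$3n$ conjugates under the normalizer of $T^n$ in $\wt B_0$. Hence the
$\psi$-weight space of $R_j/R_{j+1}$ has order at most $|R_j/R_{j+1}|^{1/(3n)}$.

Fix $i$. The possible values $z$ of $f(y_i)$ lie in one coset of $R$ in $S^*$,
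and satisfy
\[
 f(t)zf(t)^{-1}=z^{\psi(t)}\qquad(t\in T^n).
\]
Suppose that $z$ and $zu$ are two such values, with $u\in R_j$. Modulo
$R_{j+1}$, the element $u$ commutes with $z$, so its image lies in the
$\psi$-weight space of $R_j/R_{j+1}$. Passing down the series, we find at most
$|R|^{1/(3n)}$ values of $f(y_i)$.

The group $\Gamma$ is generated by $\Delta$ and $y_1,\dots,y_{3k}$. There are
therefore at most $|R|^{k/n}\leq(|N|_7)^{d-1}$ lifts for the chosen pair.
\end{proof}

\section{Proof of the main theorem}

Proposition~\ref{prop:lifts} will dispose of all chief factors except those of
characteristic $7$. We treat these first.

\begin{lemma}[Cocycles in characteristic $7$]\label{lem:seven}
Every $F\Gamma$-module $M$ satisfies $\dim Z^1(\Gamma,M)\leq(d+1)\dim M$. If
$\cM$ does not halt, then $\dim Z^1(\Gamma,M)\leq d\dim M$.
\end{lemma}

\begin{proof}
The $3$-group $Z^n$ is normal in $\Gamma_0$. Let $U$ be its space of fixed
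vectors in $M$, so that $M=U\oplus[M,Z^n]$ as a $\Gamma_0$-module. The second
summand has zero first cohomology, by the inflation--restriction sequence.
Regard $U$ as a $\Delta$-module through the retraction onto $\Gamma_0$.
Lemma~\ref{lem:delta} gives
\[
 \dim Z^1(\Gamma_0,U)\leq\dim Z^1(\Delta,U)\leq\tfrac{13}{10}\dim U.
\]
Hence
\begin{equation}\label{eq:base}
 \dim Z^1(\Gamma_0,M)\leq\dim M+\dim U.
\end{equation}

Let $M^*$ consist of the vectors that are fixed by the copies of $T$ at all
nonzero indices, and on which each scalar matrix $\lambda I$ at index $0$ acts
as multiplication by $\lambda$. The copies of $A_0$ and $B_0$ at index $0$
preserve $M^*$, so it is an $F\Lambda$-module. The group $Z^n$ acts by distinct
nontrivial characters on the $n$ translates of $M^*$ under $H$. Therefore
\begin{equation}\label{eq:packing}
 n\dim M^*\leq\dim M-\dim U.
\end{equation}

Now let $c\in Z^1(\Gamma,M)$ vanish on $\Gamma_0$. It is determined by its
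values on $y,y_1,\dots,y_{3k}$. Apply Lemma~\ref{lem:log} to these elements,
with $S=T^n$. By the first formula in \eqref{eq:cocycle}, $c$ is determined by
the vectors $c(\ell_y)$ and $c(\ell_{y_i})$. By the second,
\[
 c(\ell_{y_i})\in M^*_1,\qquad c(\ell_y)\in M^*_2,
\]
and $c(\ell_y)$ is fixed by $e_{12}(x_0)$, since this element commutes with $y$.
So these cocycles form a space of dimension at most
\[
 3k\dim M^*_1+\kappa(M^*)=k\dim M^*-k\,\delta(M^*)+\kappa(M^*).
\]
Combine this with \eqref{eq:base}, \eqref{eq:packing} and $k=(d-1)n$. Since
$d\geq2$, we obtain
\begin{equation}\label{eq:balance}
 \dim Z^1(\Gamma,M)\leq d\dim M+\kappa(M^*)-k\,\delta(M^*).
\end{equation}
Always $\kappa(M^*)\leq\dim M$. If $\cM$ does not halt, then
Proposition~\ref{prop:weights} and \eqref{eq:n} give
$\kappa(M^*)\leq k\,\delta(M^*)$.
\end{proof}

\begin{lemma}[Cocycles from solutions]\label{lem:solutions}
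If $X$ is a solution of $\Sigma$ on a nonzero space $E$, then there is a nonzero
$F\Gamma$-module $M$ with
\[
 \dim Z^1(\Gamma,M)\geq d\dim M+\dim\ker X_0.
\]
\end{lemma}

\begin{proof}
Evaluation at $X$ defines linear maps from $V$ and $W$ to $\End(E)$, compatible
with multiplication. So $A_0$ and $B_0$ act on $E^3$ by block matrices, and the
actions agree on $C$. Then $\Gamma_0$ acts on $M=(E^3)^n$, with $H$ permuting
the coordinates. Let $\Gamma$ act through its retraction onto $\Gamma_0$.

Take a pair of maps in $\Hom_{A_0}(P,E^3)\times\Hom_{B_0}(Q,E^3)$ and apply them
in every coordinate. This gives cocycles on $\wt A$ and $\wt B$ that vanish on
$\wt A_0$ and $\wt B_0$. They agree on $\wt C$, and so define a cocycle on
$\Gamma$ that vanishes on $\Gamma_0$. Different pairs give different cocycles.

The space $\Hom_{B_0}(Q,E^3)$ has dimension at least $3k\dim E=(d-1)\dim M$. For
each $\xi\in\ker X_0$, the map
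\[
 (\bar u,\lambda)\mapsto(u(X)\xi,\ \lambda\xi,\ 0)
\]
is well defined and lies in $\Hom_{A_0}(P,E^3)$. Finally, $Z^n$ fixes no nonzero
vector of $M$. Hence the coboundaries form a space of dimension $\dim M$, and no
nonzero coboundary vanishes on $\Gamma_0$. Adding the three dimensions proves
the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:completions}, $d(\cA)=\hat d(\Gamma)$.
Proposition~\ref{prop:machine} and Lemmas~\ref{lem:solutions}
and~\ref{lem:lower} show that $\hat d(\Gamma)\geq d$, and that
$\hat d(\Gamma)\geq d+1$ if $\cM$ halts.

For the reverse inequalities, we verify the hypotheses of
Lemma~\ref{lem:upper}, with $m=d+1$ if $\cM$ halts and $m=d$ otherwise. Modules
of characteristic $7$ are covered by Lemma~\ref{lem:seven}. If $M$ has any other
characteristic, then $|M|_7=1$, and Proposition~\ref{prop:lifts} gives
\[
 \dim Z^1(\Gamma,M)\leq\tfrac{13}{10}\dim M\leq d\dim M.
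\]
Now let $N$ be a nonabelian minimal normal subgroup of a finite group $L$. By
Propositions~\ref{prop:lifts} and~\ref{prop:sylow}, the number of lifts of a
homomorphism $\Gamma\to L/N$ is at most
\begin{equation}\label{eq:final}
 |N|^{13/10+(d-1)/2}\leq|N|^{d-1/5}\leq|N|^d/2.
\end{equation}
Here the first inequality uses $d\geq2$, and the second uses $|N|\geq60>2^5$.
Thus $\hat d(\Gamma)\leq m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (1) follows from Theorem~\ref{thm:main} and Minsky's theorem. Part (2)
follows by Lemma~\ref{lem:completions}, since a finite presentation of $A*_CB$
can be written down from the amalgam. A computable bound as in (3) would allow
us to decide (1) by examining finitely many groups.
\end{proof}

\begin{remark}
The argument rests on the difference between \eqref{eq:balance} and
\eqref{eq:final}. An abelian chief factor of characteristic $7$ can consist
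entirely of the weights that occur in $Q^n$, and then it uses all $d$
generators. In a nonabelian chief factor these weights are confined to a Sylow
$7$-subgroup, which halves their contribution. The machine can therefore affect
the answer only through cohomology. The excess obtained in
Lemma~\ref{lem:solutions} is small compared with $\dim M$. For this reason the
proof does not decide whether $d(\cA)$ can be approximated to within an additive
constant. It also leaves open whether $d(\cA)$ is computable when $C=1$.
\end{remark}

\section*{Dependencies}

No computer calculation is used. The classification of finite simple groups
enters only through Propositions~\ref{prop:crown}, \ref{prop:half}
and~\ref{prop:sylow}, which are needed for the upper bound on nonabelian chief
factors. Sections~3 and~4 are independent of it.

\end{document}
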